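\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\crn}{\operatorname{cr}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title{Extremal Families of Non-homotopic Loops Are Hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Let $V_n$ be a set of $n\ge2$ points in the plane. Consider a largest family of non-homotopic loops at a point of $V_n$ with fewer than $k$ pairwise intersections and self-intersections, or a non-homotopic multigraph on $V_n$ with a given number of edges and the fewest crossings.
We prove an inverse theorem for both problems. If a nearly extremal family has $m$ members, then almost all of them are among the $m^{1+o(1)}$ shortest arcs of a hyperbolic metric on $\R^2\setminus V_n$. The metric is read off explicitly from crossing counts, and every hyperbolic metric occurs.
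The limiting form of this result is an exact rigidity theorem: among all geodesic currents on a closed surface with a given positive self-intersection number, the entropy is maximized precisely by the multiples of Liouville currents of hyperbolic metrics.
This extends Katok's theorem on Liouville entropy from Riemannian metrics to arbitrary currents, and in particular to reversible Finsler metrics of negative curvature.
\keywords{graph drawing, non-homotopic loops, curve intersections, hyperbolic surfaces, entropy rigidity}
\end{abstract}

\section{Introduction}

The \emph{crossing lemma} of Ajtai, Chv\'atal, Newborn, and Szemer\'edi~\cite{ACNS} and of Leighton~\cite{Leighton} fails for multigraphs. Pach, Tardos, and T\'oth~\cite{PTT} recovered a version of it by forbidding homotopic edges, and were led to ask how many non-homotopic loops can have few pairwise intersections. Subsequent work has estimated the \emph{size} of the extremal families. We determine their asymptotic \emph{structure} (Theorem~\ref{thm:main}), and we prove the corresponding exact statement for measures on the space of curves (Theorem~\ref{thm:currents}).

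Let $S$ be a closed orientable surface with a nonempty finite set of points, the \emph{vertices}, removed, and assume that $N:=-\chi(S)>0$. The main example is $S=\R^2\setminus V_n$ with $n\ge2$; here the point at infinity is an isolated vertex and $N=n-1$. An \emph{arc} is a curve, possibly self-intersecting, whose endpoints are vertices and whose interior lies in $S$. Homotopies are taken through arcs. A \emph{non-homotopic multigraph} $G$ is a finite set of pairwise non-homotopic unoriented arcs, called edges, none of them contractible. We write $\crn(G)$ for its number of crossings, including self-crossings and counted with multiplicity.

Let $\crn(n,m)$ be the minimum of $\crn(G)$ over such multigraphs on $V_n$ with $m$ edges. A \emph{$v$-loop} is an oriented arc with both ends at a fixed $v\in V_n$. Let $g(n,k)$ be the maximum size of a family of non-homotopic $v$-loops in which all numbers of pairwise intersections and of self-intersections are below $k$.

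Bla\v{z}ej, Opler, \v{S}ileikis, and Valtr~\cite{BOSV} proved $g(2,k)=e^{O(\sqrt k)}$, and Gir\~ao, Illingworth, Scott, and Wood~\cite{GISW} gave a bound $e^{O(nk)}$ for all $n$. Hubard and Parlier~\cite{HP} found the orders of magnitude $\ln g(n,k)=\Theta(\sqrt k)$ and $\crn(n,m)=\Theta(m^2\ln^2m)$ for every fixed $n\ge2$. Following Aougab and Souto~\cite{AS}, they use a circle packing to obtain a hyperbolic metric in which the curves of an extremal family of size $m$ have average length $O(\ln m)$. An estimate up to a constant factor cannot tell hyperbolic length from, say, word length. So it does not show whether hyperbolic geometry is only a tool here or is forced by the problem. We show that it is forced.

By a \emph{hyperbolic metric} we mean a complete one of curvature $-1$ and finite area. The \emph{length} of an arc is the length of its geodesic between the horocycles of length one at its two ends. In any such metric,
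\begin{equation}\label{eq:count}
\text{at most $\tfrac32Ne^{r}$ homotopy classes of arcs have length at most $r$}
\end{equation}
(see Section~\ref{ss:lambda}). Hence $m$ edges have average length at least $\ln(2m/3N)-1$. Every metric supplies good families of essentially this length.

\begin{proposition}\label{prop:construction}
Fix a hyperbolic metric on $\R^2\setminus V_n$. As $r\to\infty$, there are $\Omega(e^r)$ non-homotopic $v$-loops of length $r+O(1)$ for which all numbers of pairwise intersections and of self-intersections are at most $(1+o(1))\,r^2/(\pi^2N)$.
\end{proposition}

Proposition~\ref{prop:construction} is proved in Section~\ref{sec:construction} with random geodesics, in the spirit of Lalley~\cite{Lalley} and of~\cite{AS}. Our main result, proved in Section~\ref{sec:main}, goes in the opposite direction.

\begin{theorem}\label{thm:main}
Let $G$ be a non-homotopic multigraph on $S$ with $m\ge1$ edges and finitely many crossings. Put
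\[
L_0=\ln\frac{2m}{3N},\qquad L=\pi\sqrt{N\Big(\frac{2\crn(G)}{m^2}+2\Big)}.
\]
Then $L_0\le L$, and $S$ has a hyperbolic metric in which the average length of an edge of $G$ is at most
\[
L+5\sqrt{L(L-L_0)}+2\ln(6N).
\]
\end{theorem}

The point of the theorem is that nothing is lost asymptotically when $L$ is close to $L_0$. The metric is explicit. Take any triangulation of $S$ by arcs, and give each side a length proportional to the number of times $G$ has to cross it; see~\eqref{eq:metric}.

Fix $n\ge2$. We call a sequence of non-homotopic multigraphs $G$ on $V_n$, with $m\to\infty$ edges, \emph{nearly extremal} in either of two cases:
\begin{enumerate}
\item[(a)] $\crn(G)\le(1+o(1))\crn(n,m)$;
\item[(b)] $G$ comes from a family of $g(n,k)^{1-o(1)}$ loops as in the definition of $g(n,k)$, with $k\to\infty$, by keeping one loop from each nontrivial unoriented class.
\end{enumerate}

\begin{corollary}\label{cor:structure}
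For each member $G$ of a nearly extremal sequence there is a hyperbolic metric in which all but $o(m)$ edges have length $(1+o(1))\ln m$. These edges are among the $m^{1+o(1)}$ shortest arcs of the metric.
\end{corollary}

For $n=2$ there is only one hyperbolic metric, and the conclusion can be made purely combinatorial. As in~\cite{BOSV}, draw an equator through the two vertices and infinity, and record for each edge the reduced word of the gaps it crosses. The proof in~\cite{BOSV} rests on limiting the maximal two-letter subwords $abab\cdots$, which describe windings around a vertex. Their lengths turn out to be distributed like the continued fraction digits of a random real number.

\begin{corollary}\label{cor:gauss}
Let $n=2$ and $j\ge1$. Along any nearly extremal sequence, the proportion of maximal two-letter subwords that have length $j+1$ tends to $\log_2\big(1+\frac1{j(j+2)}\big)$.
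\end{corollary}

In the limit, families of curves become measures and the inverse theorem becomes exact. Let $\Sigma=\HH^2/\Gamma$ be a closed orientable hyperbolic surface. A \emph{geodesic current} is a $\Gamma$-invariant Radon measure $\mu$ on the unoriented geodesics of $\HH^2$. Bonahon~\cite{Bonahon} extended the length $\ell$ and the intersection number $i$ from closed curves to currents. He also embedded Teichm\"uller space into the space of currents, by sending a hyperbolic metric to its \emph{Liouville current}. A nonzero current defines a flip-invariant probability measure preserved by the geodesic flow. If $h(\mu)$ is the Kolmogorov--Sinai entropy of this measure, put
\[
\Ent(\mu)=\ell(\mu)\,h(\mu),\qquad \Ent(0)=0 .
\]
By Abramov's formula~\cite{Abramov}, $\Ent(\mu)$ does not depend on the metric of $\Sigma$. So both sides of the next inequality are topological.

\begin{theorem}\label{thm:currents}
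Every geodesic current $\mu$ on $\Sigma$ satisfies
\[
\Ent(\mu)^2\le\pi^2\,|\chi(\Sigma)|\;i(\mu,\mu).
\]
If $i(\mu,\mu)>0$, then equality holds if and only if $\mu$ is a multiple of the Liouville current of a hyperbolic metric on $\Sigma$.
\end{theorem}

Theorem~\ref{thm:currents} is proved in Section~\ref{sec:currents}. Torkaman~\cite{Torkaman} showed that small self-intersection forces small entropy. Parlier~\cite{Parlier} bounded the number of closed geodesics of bounded length with at most $K$ self-intersections by $e^{2\pi\sqrt{|\chi|K}}$ times a polynomial factor. The main content of Theorem~\ref{thm:currents} is the case of equality, which identifies Teichm\"uller space as the solution set of an extremal problem about crossings.

For the currents of negatively curved Riemannian metrics, Theorem~\ref{thm:currents} is a theorem of Katok~\cite{Katok}. His proof compares a metric with the hyperbolic metric in its conformal class, which is not available even for Finsler metrics. We are not aware of an earlier proof of the following special case.

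\begin{corollary}\label{cor:finsler}
Let $F$ be a reversible Finsler metric of negative flag curvature on $\Sigma$, with Holmes--Thompson area $A$ and Liouville entropy $h$. Then $h^2A\le2\pi|\chi(\Sigma)|$. Equality holds if and only if $F$ has the marked length spectrum of a Riemannian metric of constant curvature.
\end{corollary}

Both theorems come from one observation. Sort the curves entering a triangle by where they come from, and record whether each turns left or right. This gives a Young diagram whose cells are crossings. (Such encodings go back to Gessel and Reutenauer~\cite{GR} and are familiar for Lorenz knots~\cite{Dehornoy}.) In an extremal family each diagram must approach Vershik's limit shape~\cite{Vershik} of a random partition,
\begin{equation}\label{eq:curve}
e^{-x}+e^{-y}=1.
\end{equation}
But \eqref{eq:curve} is also the Ptolemy relation of hyperbolic geometry.

Corollary~\ref{cor:structure} locates an extremal family only up to a factor $m^{o(1)}$ in size, and we do not treat loops based outside $V_n$. The exact extremal families remain unknown.

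\section{Setup and Notation}\label{sec:setup}

\subsection{Triangles and flags}

We write $\partial$ for the circle at infinity of $\HH^2$, and $(a,b)$ for the open counterclockwise interval of $\partial$ from $a$ to $b$, ordered in that direction. For $u\in\partial$ we also use two formal points $u^-$ and $u^+$, lying immediately before and after $u$.

Suppose we are given a family of ideal triangles with disjoint interiors. A \emph{flag} $\tau=(a,b,c)$ is one of these triangles with its vertices listed counterclockwise. We think of it as entered through the side $ab$. The flag \emph{splits} four points if two of them lie in $(a,b)$, one in $(b,c)$, and one in $(c,a)$.

\begin{lemma}\label{lem:two}
Any four points, formal or not, are split by at most two flags.
\end{lemma}

\begin{proof}
Say that a triangle separates three points if each of its three intervals contains one of them. For two distinct triangles, two intervals of one lie in a single interval of the other. So each triple is separated by at most one triangle. The triangle of a splitting flag separates two of the four triples, and it determines the flag. \qed
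\end{proof}

\subsection{Lifts, corners and boxes}\label{ss:boxes}

Write $S=\HH^2/\Gamma$ for an auxiliary hyperbolic metric, and let $P\subset\partial$ be the set of parabolic fixed points. Fix an ideal triangulation of $S$. It has $2N$ triangles, and it lifts to a triangulation of $\HH^2$ with vertex set $P$. The group $\Gamma$ acts freely on its flags, with $6N$ orbits. The symbol $\sum_\tau$ always denotes a sum over representatives of these orbits.

Each lift of an edge of $G$ joins two distinct points $u,w\in P$, and these determine the homotopy class of the edge. We then write $u\sim w$ and call the geodesic $uw$ a \emph{chord}. The oriented chords form $2m$ free orbits. Chords are locally finite, and a geodesic with ends in $P$ crosses only finitely many of them.

If two chords cross, so do the corresponding lifts of the drawn edges. Hence there are at most $\crn(G)$ orbits of unordered pairs of crossing chords.

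To \emph{shift} a point $u$ is to replace it by $u^-$ or $u^+$ with equal probability, independently for distinct points. Let $\omega_{ab}(u)$ be the probability that the shifted $u$ lies in $(a,b)$. It equals $1$ on $(a,b)$, equals $\frac12$ at $a$ and $b$, and is $0$ elsewhere. The \emph{weight} of the corner $\kappa$ at $a$ of a triangle $(a,b,c)$ is $m_\kappa=\sum_{w\sim a}\omega_{bc}(w)$. Summing over the $6N$ orbits of corners gives
\begin{equation}\label{eq:corners}
\sum_\kappa m_\kappa=2m .
\end{equation}

For distinct $a,b\in P$, let $\delta(a,b)$ be the number of chords crossing $ab$, decreased by $\frac12$ if $a\sim b$. For distinct $a,b,c,d\in P$ in counterclockwise order, define the weight of a \emph{box} by
\[
W(a,b;c,d)=\sum_{(u,w):\,u\sim w}\omega_{ab}(u)\,\omega_{cd}(w).
\]

\begin{lemma}\label{lem:box}
$2W(a,b;c,d)=\delta(a,c)+\delta(b,d)-\delta(b,c)-\delta(a,d)$.
\end{lemma}

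\begin{proof}
Take a geodesic with no end in $\{a,b,c,d\}$, and count its crossings with $ac$ and $bd$ minus its crossings with $bc$ and $ad$. The result is $2$ if it joins $(a,b)$ to $(c,d)$, and $0$ otherwise. Apply this to a chord $uw$ with shifted ends and take expectations. The shifted chord crosses $ac$ with probability
\[
[\,uw\text{ crosses }ac\,]-\tfrac12\big[\{u,w\}=\{a,c\}\big]+\tfrac12\big|\{u,w\}\cap\{a,c\}\big| ,
\]
and likewise for the other three pairs. The last terms cancel in the alternating sum, since each of $a,b,c,d$ occurs once with each sign. Now sum over all chords. \qed
\end{proof}

\subsection{Lambda lengths}\label{ss:lambda}

Consider a hyperbolic metric on $S$ together with a horocycle around each vertex. For $a,b\in P$, let $\lambda(a,b)=e^{l/2}$, where $l$ is the signed distance between the lifted horocycles at $a$ and $b$. We use three facts due to Penner~\cite{Penner}.
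\begin{enumerate}
\item[(P1)] The values of $\lambda$ on the sides of an ideal triangulation of $S$ can be prescribed to be arbitrary positive numbers.
\item[(P2)] For $a,z,b,c$ in cyclic order, $\lambda(a,b)\lambda(z,c)=\lambda(z,b)\lambda(a,c)+\lambda(z,a)\lambda(b,c)$.
\item[(P3)] The piece of the horocycle at $a$ between $ab$ and $ac$ has length $\lambda(b,c)/(\lambda(a,b)\lambda(a,c))$.
\end{enumerate}
If the closed horocycles at the ends of an arc $ab$ have lengths $\theta$ and $\theta'$, then the length of the arc, as defined in the introduction, is
\begin{equation}\label{eq:length}
2\ln\lambda(a,b)+\ln\theta+\ln\theta'.
\end{equation}

To see \eqref{eq:count}, recall that the horoballs bounded by horocycles of length one are embedded and disjoint. In particular, lengths are nonnegative. Put a vertex at $\infty$ in the upper half-plane, with stabilizer generated by $z\mapsto z+1$. Oriented arcs from it of length at most $r$ correspond to horoballs of diameter at least $e^{-r}$, modulo translation. Their base points are at least $e^{-r}$ apart, so there are at most $e^r$ of them. Finally, there are at most $N+2\le3N$ vertices.

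\section{Profiles}

\subsection{General profiles}

A \emph{profile} is a measurable function $p:\R\to[0,1]$ for which
\[
x(s)=\int_{-\infty}^sp\qquad\text{and}\qquad y(s)=\int_s^\infty(1-p)
\]
are finite. Since $(x-y)'=1$, we can and do translate $p$ so that $x(s)-y(s)=s$. The curve $(x(s),y(s))$ bounds a continuous Young diagram. Writing $H(p)=-p\ln p-(1-p)\ln(1-p)$, we define the \emph{area} and the \emph{entropy} of $p$ by
\[
A(p)=\iint_{s<s'}p(s)\big(1-p(s')\big)\,ds\,ds',\qquad E(p)=\int H(p(s))\,ds .
\]
The deviation from the curve \eqref{eq:curve} is measured by
\begin{equation}\label{eq:psi}
\psi(s)=\ln\big(e^{-x(s)}+e^{-y(s)}\big)=\ln(1+e^s)-x(s)=\ln(1+e^{-s})-y(s).
\end{equation}
The next lemma is a stable form of the variational principle behind the limit shape of partitions. We write $\psi_+=\max\{\psi,0\}$.

\begin{lemma}\label{lem:profile}
If $A(p)<\infty$, then $\Delta:=A(p)+\frac{\pi^2}6-E(p)$ is nonnegative, and
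\[
\int\psi_+\le4\sqrt\Delta,\qquad \sup|\psi|\le\Delta+3\sqrt\Delta .
\]
\end{lemma}

\begin{proof}
Let $q=p$ on the negative half-line and $q=1-p$ on the positive one, and let $q_*(s)=1/(1+e^{|s|})$. We have $A(p)=\int py$, and
\begin{align*}
\int_{-\infty}^0py&=\int_{-\infty}^0p\,(x+|s|)=\tfrac12x(0)^2+\int_{-\infty}^0|s|q,\\
\int_0^\infty py&=\int_0^\infty y-\int_0^\infty(1-p)y=\int_0^\infty sq-\tfrac12y(0)^2 .
\end{align*}
As $x(0)=y(0)$, we get $A(p)=\int|s|q$. The relative entropy of the Bernoulli distributions with parameters $q$ and $q_*$ is
\[
D(q\,\|\,q_*)=-H(q)+|s|q+\ln(1+e^{-|s|}).
\]
The last term has integral $\pi^2/6$, so $\Delta=\int D(q\,\|\,q_*)\ge0$. Relative entropy dominates the squared Hellinger distance. Therefore $\beta=|\sqrt q-\sqrt{q_*}|$ satisfies $\int\beta^2\le\Delta$.

By \eqref{eq:psi}, $\psi(s)$ equals $\int_{-\infty}^s(q_*-q)$ for $s\le0$ and $\int_s^\infty(q_*-q)$ for $s\ge0$. Moreover,
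\[
(q_*-q)_+\le2\beta\sqrt{q_*},\qquad |q_*-q|\le\beta^2+2\beta\sqrt{q_*}.
\]
Since $\int q_*\le2$ and $\int s^2q_*\le4$, the Cauchy--Schwarz inequality gives
\[
\int\psi_+\le\int|s|(q_*-q)_+\le4\sqrt\Delta,\qquad|\psi|\le\int|q_*-q|\le\Delta+2\sqrt{2\Delta}.
\]
This proves the lemma. \qed
\end{proof}

\subsection{Profiles of a multigraph}

Fix a scale $t>0$ and a flag $\tau=(a,b,c)$. For $z\in P\cap(a,b)$, put
\[
r_z=\sum_{w\sim z}\omega_{bc}(w),\qquad l_z=\sum_{w\sim z}\omega_{ca}(w),\qquad n_z=r_z+l_z=\sum_{w\sim z}\omega_{ba}(w).
\]
By local finiteness, the points with $r_z>0$ can accumulate only at $b$, and those with $l_z>0$ only at $a$. Lay out intervals $I_z\subset\R$ of lengths $tn_z$ consecutively, in the order of $(a,b)$. Let $p_\tau=r_z/n_z$ on each nondegenerate $I_z$. Let $p_\tau=0$ to the left of all the intervals and $p_\tau=1$ to their right. This is a profile, and we denote the associated quantities by $\psi_\tau$ and $\Delta_\tau$.

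Let $s_z$ be the midpoint of $I_z$. Then $x(s_z)=t\big(\sum_{a<z'<z}r_{z'}+\frac12r_z\big)$. This differs from $tW(a,z;b,c)$ only by the terms with $u=a$, which add $\frac t2m_\kappa\le tm$ for the corner $\kappa$ at $a$. The same holds for $y$. Thus
\begin{equation}\label{eq:mid}
0\le tW(a,z;b,c)-x(s_z)\le tm,\qquad 0\le tW(z,b;c,a)-y(s_z)\le tm .
\end{equation}

\begin{lemma}\label{lem:sums}
We have $\sum_\tau E(p_\tau)\ge2tmL_0$ and $\sum_\tau A(p_\tau)\le t^2\big(2\crn(G)+2m^2\big)$.
\end{lemma}

\begin{proof}
Directly from the definitions,
\begin{align*}
E(p_\tau)&=t\sum_z\big(n_z\ln n_z-r_z\ln r_z-l_z\ln l_z\big),\\
A(p_\tau)&=t^2\Big(\tfrac12\sum_zr_zl_z+\sum_{z<z'}r_zl_{z'}\Big).
\end{align*}
We regroup the sums over pairs $(\tau,z)$ according to $z$. For fixed $z$, the flags with $z\in(a,b)$ form infinite binary trees directed away from $z$, one for each corner $\kappa$ at $z$. The root lies across the side opposite to $\kappa$. Give each flag the weight $n_z$. Then the root has weight $m_\kappa$, and the two children of a flag have weights $r_z$ and $l_z$.

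Along every branch the intervals $(b,a)$ shrink to a point, and every neighbor of $z$ is a vertex of the triangulation. Hence all sufficiently deep flags have weight $0$ or $\frac12$. The sums over one tree therefore telescope:
\[
\sum\big(n_z\ln n_z-r_z\ln r_z-l_z\ln l_z\big)=m_\kappa\ln(2m_\kappa),\qquad \sum r_zl_z\le\tfrac12m_\kappa^2 .
\]
By \eqref{eq:corners} and convexity, $\sum_\kappa m_\kappa\ln(2m_\kappa)\ge2m\ln\frac{4m}{6N}=2mL_0$. This proves the first claim. It also follows that the terms $\frac12r_zl_z$ add up to at most $\frac14(2m)^2=m^2$.

It remains to bound $\sum_\tau\sum_{z<z'}r_zl_{z'}$. Here a pair of chords $zw$, $z'w'$ with $a<z<z'<b$ contributes $\omega_{bc}(w)\,\omega_{ca}(w')$. Suppose the contribution is nonzero.

If $w=w'$, then $w=c$ and the contribution is $\frac14$. There are at most $\frac12m_\kappa^2$ such pairs, where $\kappa$ is the corner at $c$. Their total over all flags is at most $\frac12m^2$.

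If $w\ne w'$, then $z,z',w,w'$ are in cyclic order, so the chords cross. The contribution is at most the probability that $\tau$ splits the four shifted ends. By Lemma~\ref{lem:two}, each orbit of crossing pairs contributes at most $2$ in total.

Altogether, $\sum_\tau A(p_\tau)\le t^2\big(m^2+\frac12m^2+2\crn(G)\big)$. \qed
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Choose the scale $t=\pi^2N/(mL)$, so that $t^2(2\crn(G)+2m^2)=\pi^2N$. There are $6N$ orbits of flags, so Lemmas~\ref{lem:profile} and~\ref{lem:sums} give
\begin{equation}\label{eq:deficit}
0\le\sum_\tau\Delta_\tau\le\pi^2N+\pi^2N-2tmL_0=2\pi^2N\,\frac{L-L_0}L .
\end{equation}
In particular, $L_0\le L$.

For all distinct $a,b\in P$, define
\begin{equation}\label{eq:metric}
\Lambda(a,b)=e^{t\delta(a,b)/2}.
\end{equation}
By (P1), there is a hyperbolic metric with horocycles for which $\lambda=\Lambda$ on the sides of the triangulation. We show that this metric works, by comparing $\lambda$ with $\Lambda$ on the chords. Put $\varrho=\lambda/\Lambda$.

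Let $\tau=(a,b,c)$ be a flag and $z\in P\cap(a,b)$. Divide (P2) by $\Lambda(a,b)\Lambda(z,c)$ and apply Lemma~\ref{lem:box}. Since $\varrho=1$ on the three sides of $\tau$, we obtain
\begin{equation}\label{eq:recursion}
\varrho(z,c)=e^{-tW(a,z;b,c)}\,\varrho(z,b)+e^{-tW(z,b;c,a)}\,\varrho(z,a).
\end{equation}
By \eqref{eq:mid}, the sum $Z(\tau,z)$ of the two coefficients satisfies
\begin{equation}\label{eq:Z}
\psi_\tau(s_z)-tm\le\ln Z(\tau,z)\le\psi_\tau(s_z).
\end{equation}

Consider an oriented chord $zw$. Let $\tau_i=(a_i,b_i,c_i)$, $i=1,\dots,j$, be the successive flags that it enters by crossing a side $a_ib_i$. If $j=0$, the chord is itself a side and $\varrho(z,w)=1$. Otherwise $\varrho(z,a_1)=\varrho(z,b_1)=1$ and $c_j=w$. Each side $a_{i+1}b_{i+1}$ joins $c_i$ to $a_i$ or $b_i$. So by \eqref{eq:recursion}, the quantity $\max\{\varrho(z,a_i),\varrho(z,b_i)\}$ grows in one step by a factor of at most $\max\{1,Z(\tau_i,z)\}$. Hence
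\[
\ln\varrho(z,w)\le\sum_{i=1}^j\big(\ln Z(\tau_i,z)\big)_+ .
\]

Sum this over the $2m$ orbits of oriented chords. A pair $(\tau,z)$ is used by at most $n_z$ chords. The function $x$ is affine on $I_z$, so $(\psi_\tau)_+$ is convex there by \eqref{eq:psi}. Its value at the midpoint $s_z$ is thus at most its average over $I_z$. Using \eqref{eq:Z}, Lemma~\ref{lem:profile}, and \eqref{eq:deficit}, we get
\begin{align*}
\sum_{e\in G}2\ln\varrho(e)&\le\sum_\tau\sum_zn_z\,\psi_\tau(s_z)_+\le\frac1t\sum_\tau\int(\psi_\tau)_+\le\frac4t\sum_\tau\sqrt{\Delta_\tau}\\
&\le\frac4t\sqrt{6N\cdot2\pi^2N\,\frac{L-L_0}L}=\frac{4\sqrt{12}}\pi\,m\sqrt{L(L-L_0)} .
\end{align*}
We also have $\sum_{e\in G}2\ln\Lambda(e)=t\sum_{e\in G}\delta(e)\le2t\crn(G)$. Since $4\sqrt{12}/\pi<5$,
\begin{equation}\label{eq:average}
\frac1m\sum_{e\in G}2\ln\lambda(e)\le\frac{2t\crn(G)}m+5\sqrt{L(L-L_0)} .
\end{equation}

Finally we normalize the horocycles. In a triangle $(a,b,c)$, a chord crossing $bc$ either crosses one of the other two sides or ends at $a$. So $\delta(b,c)-\delta(a,b)-\delta(a,c)\le m_\kappa\le2m$, where $\kappa$ is the corner at $a$. By (P3), each corner contributes at most $e^{tm}$ to the length of a horocycle, and each closed horocycle has length at most $6Ne^{tm}$. By \eqref{eq:length}, the average length of an edge exceeds the right side of \eqref{eq:average} by at most $2tm+2\ln(6N)$. As $2t\crn(G)/m+2tm=L$, the theorem follows. \qed

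\subsection{Proof of Corollary~\ref{cor:structure}}

We first show that $L=(1+o(1))\ln m$ along a nearly extremal sequence. The lower bound is $L\ge L_0$.

In case (a), Proposition~\ref{prop:construction} with $r=\ln m+O(1)$ gives
\[
\crn(n,m)\le(1+o(1))\frac{m^2\ln^2m}{2\pi^2N},
\]
which is the required upper bound. In case (b), Proposition~\ref{prop:construction} gives $\ln m\ge(1-o(1))\pi\sqrt{Nk}$. On the other hand $2\crn(G)\le km(m+1)$, so $L\le(1+o(1))\pi\sqrt{Nk}$.

By Theorem~\ref{thm:main}, the average length is at most $(1+o(1))\ln m$. Lengths are nonnegative, and by \eqref{eq:count} only $o(m)$ edges are shorter than $\ln m-\ln\ln m$. By Markov's inequality, all but $o(m)$ edges have length $(1+o(1))\ln m$. The last assertion is \eqref{eq:count} again. \qed

\subsection{Proof of Corollary~\ref{cor:gauss}}

Use the triangulation formed by the three gaps of the equator. We have just seen that $L/L_0\to1$. So all $\Delta_\tau\to0$ by \eqref{eq:deficit}, and also $tm=\pi^2/L\to0$. By Lemma~\ref{lem:profile} and \eqref{eq:Z}, $Z(\tau,z)\to1$ uniformly. By induction, \eqref{eq:recursion} then gives $\varrho(a,b)\to1$ for each fixed pair $a,b\in P$.

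The hyperbolic metric is unique, and the lifted triangulation is the Farey tessellation of the upper half-plane. Lemma~\ref{lem:box} therefore gives
\begin{equation}\label{eq:crossratio}
tW(a,b;c,d)=\ln\frac{\lambda(a,c)\lambda(b,d)}{\lambda(b,c)\lambda(a,d)}+o(1)=\ln\frac{(c-a)(d-b)}{(c-b)(d-a)}+o(1).
\end{equation}

A maximal two-letter subword of length $j+1$ corresponds, up to $\Gamma$, to a chord together with a point of $P$ such that the chord crosses exactly $j+1$ sides ending at that point. Move the point to $\infty$ and the leftmost of these sides to the imaginary axis. There are six such normalizations up to $\Gamma$. In each of them we are counting the chords from $[-1,0)$ to $(j,j+1]$.

This count differs from $W(-1,0;j,j+1)$ only through chords ending at one of the four points. Seen from each of these points, the opposite interval lies in a single corner, so the difference is $O(m)=o(1/t)$. By \eqref{eq:crossratio}, the number of subwords of length $j+1$ is
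\[
\frac6t\Big(\ln\frac{(j+1)^2}{j(j+2)}+o(1)\Big).
\]
The same argument with $W(-1,0;1,\infty)$ shows that the number of all maximal two-letter subwords is $\frac6t(\ln2+o(1))$. \qed

\section{Proof of Theorem~\ref{thm:currents}}\label{sec:currents}

In this section $N=|\chi(\Sigma)|$. We view a current $\mu$ as a symmetric measure on ordered pairs of distinct points of $\partial$. For disjoint intervals, $\mu(I\times J)$ is the mass of the geodesics joining $I$ and $J$. The measure $M=\mu\times dt$ on the unit tangent bundle of $\Sigma$ then has mass $2\ell(\mu)$. The number $i(\mu,\mu)$ is the mass, modulo $\Gamma$, of the ordered pairs of crossing unoriented geodesics.

We use the following known results.
\begin{enumerate}
\item[(K1)] If $\mu$ gives no mass to lifts of closed geodesics, then the geodesics with any given endpoint have mass zero~\cite[Section~8.2]{Martelli}.
\item[(K2)] Disintegrate $\mu$ over the first endpoint $\xi$ into measures $\mu_\xi$ on $\partial\setminus\{\xi\}$. Up to scalars, these are the conditional measures of $M$ on unstable horocycles. For $M$-almost every vector, with endpoints $(\xi,\eta)$, the limit
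\[
\mathbf h=\lim_{\varepsilon\to0}\frac{\ln\mu_\xi(B(\eta,\varepsilon))}{\ln\varepsilon}
\]
exists, and $\int\mathbf h\,dM=2\Ent(\mu)$. This is the entropy formula of Ledrappier and Young~\cite{LY}, the unstable Lyapunov exponent being $1$.
\item[(K3)] A current is the Liouville current of a hyperbolic metric if and only if
\begin{equation}\label{eq:bonahon}
e^{-\mu([a,z]\times[b,c])}+e^{-\mu([z,b]\times[c,a])}=1
\end{equation}
for all $a,z,b,c$ in cyclic order. Its self-intersection number and its length in that metric both equal $\pi^2N$ (Bonahon~\cite{Bonahon}).
\item[(K4)] If $\Gamma'\le\Gamma$ is finitely generated, then every compact subset of $\HH^2/\Gamma'$ embeds in an intermediate finite cover of $\Sigma$ (Scott~\cite{Scott}).
\end{enumerate}

A Liouville current has $h=1$ in its own metric. So by (K3), it and its multiples attain equality in Theorem~\ref{thm:currents}.

For the remaining assertions we may assume that $\mu$ gives no mass to lifts of closed geodesics. Indeed, write $\mu=\mu_0+\mu_1$, where $\mu_1$ is the part carried by them. Then $\Ent(\mu)=\Ent(\mu_0)$ and $i(\mu,\mu)\ge i(\mu_0,\mu_0)+2i(\mu_0,\mu_1)$, so the inequality for $\mu_0$ implies that for $\mu$. If $\mu$ attains equality with $i(\mu,\mu)>0$, then so does $\mu_0$, and $i(\mu_0,\mu_1)=0$. Once $\mu_0$ is known to be a positive multiple of a Liouville current, this says that $\mu_1$ has length zero, so $\mu_1=0$.

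\subsection{Profiles of a current}

Take a pants decomposition of $\Sigma$, and cut each pair of pants into two ideal triangles spiraling towards its three boundary geodesics. In $\HH^2$ we obtain a closed union of countably many disjoint geodesics, the \emph{leaves}. Their complement consists of ideal triangles, and the flags again form $6N$ free orbits. By (K1), the geodesics that share an endpoint with a leaf have mass zero, and we ignore them.

For a flag $\tau=(a,b,c)$, the measure $\nu_\tau=\mu(\,\cdot\times(b,a))$ on $(a,b)$ is locally finite and has no atoms. Its distribution function $s(z)$ identifies it with Lebesgue measure on an interval of $\R$. On that interval define
\[
p_\tau(s(\xi))=\frac{\mu_\xi((b,c))}{\mu_\xi((b,a))},
\]
which is the density of $\mu(\,\cdot\times(b,c))$ with respect to $\nu_\tau$. Extend $p_\tau$ by $0$ to the left and by $1$ to the right. For $z\in(a,b)$ we have
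\begin{equation}\label{eq:xy}
x(s(z))=\mu([a,z]\times[b,c]),\qquad y(s(z))=\mu([z,b]\times[c,a]).
\end{equation}
Both are finite, so $p_\tau$ is a profile. Its area is the mass of the unordered pairs of crossing geodesics whose four ends are split by $\tau$. Lemma~\ref{lem:two} gives
\begin{equation}\label{eq:areacurrent}
\sum_\tau A(p_\tau)\le i(\mu,\mu).
\end{equation}

\begin{lemma}\label{lem:entropy}
$\sum_\tau E(p_\tau)\ge2\Ent(\mu)$.
\end{lemma}

\begin{proof}
Follow a typical geodesic from $\xi$ to $\eta$. If it crosses a leaf at time $T$, let $J_T$ be the interval cut off by this leaf that contains $\eta$, and put $f(T)=\mu_\xi(J_T)\in(0,\infty)$. If it enters a triangle at time $T$ and leaves it at time $T'$, charge the \emph{cost} $\ln(f(T)/f(T'))\ge0$ at time $T$.

At a flag $\tau$ the cost is $-\ln p_\tau(s(\xi))$ or $-\ln(1-p_\tau(s(\xi)))$, according to the exit side. Its integral with respect to $\mu$ is therefore $E(p_\tau)$. For a unit vector $u$, let $\Phi(u)$ be the total cost charged at times in $[0,1)$. This function descends to $\Sigma$, and unfolding gives
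\[
\int\Phi\,dM=\sum_\tau E(p_\tau).
\]
This is finite by \eqref{eq:areacurrent} and Lemma~\ref{lem:profile}.

We claim that the costs charged in $[T_0,T_1)$ add up to $\ln(f(T_0)/f(T_1))$, for any two crossing times $T_0<T_1$. This needs an argument, since infinitely many triangles may be crossed in between. Let $\zeta\in J_{T_0}\setminus J_{T_1}$ be a point that is not an end of a leaf, and let $T$ be the supremum of the crossing times whose interval contains $\zeta$. The union of the leaves is closed, so $T$ is a crossing time and $\zeta\in J_T$. Crossing times cannot accumulate at $T$ from above, because nearby intervals would contain $\zeta$ too. So the geodesic enters a triangle at time $T$, and $\zeta\in J_T\setminus J_{T'}$ for the exit time $T'$.

Thus the sets $J_T\setminus J_{T'}$ of the crossed triangles partition $J_{T_0}\setminus J_{T_1}$, up to ends of leaves. These ends form a $\mu_\xi$-null set for almost every $\xi$. Hence the intervals $[f(T'),f(T)]$ tile $[f(T_1),f(T_0)]$ up to a Lebesgue-null set. Integrating $df/f$ proves the claim.

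A typical geodesic crosses some leaf transversally. By Poincar\'e recurrence, it then crosses leaves at angles bounded away from zero at times $T_j\to\infty$. At these times $J_{T_j}\subset B(\eta,Ce^{-T_j})$, with $C$ independent of $j$. By (K2) and the claim, the cost up to time $T_j$ is at least $(\mathbf h-o(1))T_j$. So the Birkhoff average of $\Phi$ is at least $\mathbf h$ almost everywhere, and $\int\Phi\,dM\ge\int\mathbf h\,dM=2\Ent(\mu)$. \qed
\end{proof}

Combining Lemma~\ref{lem:profile}, \eqref{eq:areacurrent}, and Lemma~\ref{lem:entropy}, we obtain
\begin{equation}\label{eq:deficitcurrent}
0\le\sum_\tau\Delta_\tau\le i(\mu,\mu)+\pi^2N-2\Ent(\mu).
\end{equation}
Applied to $t\mu$, this reads $2t\Ent(\mu)\le t^2\,i(\mu,\mu)+\pi^2N$ for all $t>0$. That is the inequality of the theorem.

\subsection{The case of equality}

Suppose that equality holds and $i(\mu,\mu)>0$. Scale $\mu$ so that $i(\mu,\mu)=\Ent(\mu)=\pi^2N$. By \eqref{eq:deficitcurrent} every $\Delta_\tau$ vanishes, and by Lemma~\ref{lem:profile} so does every $\psi_\tau$. In view of \eqref{eq:xy}, the identity \eqref{eq:bonahon} holds for every flag $(a,b,c)$ and every $z\in(a,b)$.

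The pants decomposition and the directions of spiraling were arbitrary. Moreover, passing to a finite cover multiplies $N$, $i(\mu,\mu)$, and $\Ent(\mu)$ by the degree, so equality and the scaling both persist. Hence \eqref{eq:bonahon} holds whenever $(a,b,c)$ is a triangle of such a decomposition of any finite cover of $\Sigma$. We show that these triangles are dense among all ideal triangles.

Denote by $\gamma_+$ and $\gamma_-$ the attracting and repelling fixed points of $\gamma\in\Gamma\setminus\{1\}$. The pairs $(\gamma_+,\gamma_-)$ are dense in $\partial\times\partial$. So any triple of points can be approximated by $\{\alpha_+,\beta_+,\beta_-\}$, where $\alpha,\beta\in\Gamma$ have disjoint axes.

For large $j$, the group $\langle\alpha^j,\beta^j\rangle$ is a Schottky group whose convex core is a pair of pants. After replacing $\beta$ by $\beta^{-1}$ if necessary, the three boundary curves are represented by $\alpha^j$, $\beta^j$, and $\alpha^j\beta^j$. Choosing one end of each of their three axes amounts to choosing the three directions of spiraling, and the chosen ends span a triangle of the resulting decomposition of the pants. By (K4), the pants embed in a finite cover, where they extend to a pants decomposition. Finally, the triangle $\{\alpha_+,\beta_+,(\alpha^j\beta^j)_-\}$ tends to $\{\alpha_+,\beta_+,\beta_-\}$ as $j\to\infty$. This proves density.

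By (K1), the left side of \eqref{eq:bonahon} is continuous in the four points. So \eqref{eq:bonahon} holds for all quadruples, and $\mu$ is a Liouville current by (K3). \qed

\subsection{Proof of Corollary~\ref{cor:finsler}}

In the universal cover, $F$-geodesics correspond bijectively to pairs of distinct points of $\partial$. Two of them cross, and then only once, exactly when their ends alternate. The geodesic flow of $F$ is orbit equivalent to the hyperbolic one under this correspondence (see~\cite{Egloff}).

Let $\mu$ be half of the symplectic measure on oriented $F$-geodesics. It is symmetric because $F$ is reversible. By the Crofton formula for Finsler surfaces~\cite{AB}, the unoriented geodesics crossing a geodesic segment have $\mu$-mass equal to its $F$-length. So $i(\mu,\cdot)$ is the $F$-length $\ell_F$.

The Liouville measure of $F$ has total mass $2\pi A$, by the definition of the Holmes--Thompson area. Hence $i(\mu,\mu)=\ell_F(\mu)=\pi A/2$. By Abramov's formula, $\Ent(\mu)=h\,\pi A/2$. Theorem~\ref{thm:currents} now gives $h^2A\le2\pi N$, with equality exactly when $\mu$ is a multiple of a hyperbolic Liouville current. A current is determined by its intersection numbers with closed curves~\cite{Otal}, so this is the stated condition on the marked length spectrum. \qed

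\section{Proof of Proposition~\ref{prop:construction}}\label{sec:construction}

We may take $r$ to be an integer. Let $\varphi^T$ be the geodesic flow of the given metric and $\nu$ the Liouville probability measure, for which the flow is mixing. For a unit vector $u$ at depth $d$ inside a horocycle of length one, put $Y(u)=e^d$; elsewhere put $Y(u)=1$. Then $\nu(Y>y)=O(1/y)$, so $Y^{3/4}$ is integrable.

Fix lifts of the closed unit segments starting at $u$ and $u'$. Let $Q(u,u')$ be the number of deck transformations that make the second lift meet the first. The function $Q$ is upper semicontinuous, and $Q(u,u')=O(\min\{Y(u),Y(u')\})$. The surface has area $2\pi N$, so Poincar\'e's kinematic formula~\cite{Santalo} gives
\[
\iint Q\,d\nu\,d\nu=\frac2{\pi\cdot2\pi N}=\frac1{\pi^2N}.
\]

Let $\nu_u$ be the uniform distribution on $\varphi^0u,\dots,\varphi^{r-1}u$. By the ergodic theorem, there are sets $\Omega_r$ with $\nu(\Omega_r)\to1$ such that, uniformly for $u\in\Omega_r$, the measures $\nu_u$ tend weakly to $\nu$ and $\int Y^{3/4}d\nu_u=O(1)$.

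For $u,u'\in\Omega_r$, the integrals $\iint Q^{3/2}d\nu_u\,d\nu_{u'}$ are then bounded. So $Q$ is uniformly integrable, and upper semicontinuity gives
\[
\iint Q\,d\nu_u\,d\nu_{u'}\le\frac{1+o(1)}{\pi^2N}
\]
uniformly. In other words, the segments of length $r$ starting at $u$ and $u'$ cross at most $(1+o(1))r^2/(\pi^2N)$ times. This includes the case $u=u'$.

Let $U$ consist of the vectors based between the horocycles of lengths $1$ and $\frac12$ around $v$ that point away from $v$, up to an angle of $\frac1{10}$. By mixing, the set of $u\in U\cap\Omega_r$ with $-\varphi^ru\in U$ has measure bounded away from zero for large $r$. Turn the segment of each such $u$ into a $v$-loop by adding, at both ends, the rays that run straight into $v$.

Distinct rays of this kind are disjoint. The number of crossings of a ray with the segment starting at $u'\in\Omega_r$ is at most a constant times
\[
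\sum_{j<r}Y(\varphi^ju')\le\Big(\sum_{j<r}Y(\varphi^ju')^{3/4}\Big)^{4/3}=O(r^{4/3}).
\]
So the loops satisfy the required bounds on intersections, provided that no two of their pieces overlap.

A lift of such a loop is a broken geodesic with two small turns that are far apart. It therefore stays within bounded distance of the geodesic with the same ends. Its two break points lie within bounded distance of the points where that geodesic meets the two horocycles of length one. So the loop has length $r+O(1)$, and its homotopy class determines both ends of the lifted segment up to a bounded error. The vectors giving any one class thus have measure $O(e^{-r})$, and $\Omega(e^r)$ classes occur with positive measure. Choosing a generic vector for each of these classes avoids overlaps and completes the proof. \qed

\end{document}
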